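\documentclass[11pt, a4paper]{amsart}
\usepackage{amsthm, amssymb, mathtools}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tS}{\widetilde{\Sigma}}
\newcommand{\eps}{\varepsilon}

\title[A curvature gap for least area fibers]{Domains of Discontinuity and a Curvature Gap for Least Area Fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A fiber of a closed hyperbolic 3-manifold which fibers over the circle must have a principal curvature of size at least $1$ somewhere. We show that a least area fiber of genus $g$ has a principal curvature greater than $1+\kappa/g^4$, where $\kappa>0$ is universal. No bound on the injectivity radius is assumed. More generally, a closed least area surface in a hyperbolic 3-manifold whose principal curvatures do not exceed this bound is incompressible and geometrically finite. Its domain of discontinuity contains a disk of fixed visual radius on both sides of every zero of the Hopf differential.
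\end{abstract}

\maketitle

\section{Introduction}

Uhlenbeck \cite{Uhl83} showed that a closed minimal surface in a hyperbolic 3-manifold with principal curvatures in $(-1,1)$ is quasi-Fuchsian. The fiber of a closed hyperbolic mapping torus lies at the opposite extreme, since its limit set is the whole sphere. A least area fiber, which exists by \cite{SY79}, \cite{SU82} and \cite{FHS83}, therefore has a principal curvature of size at least $1$. It has been an open problem whether this curvature stays a definite amount above $1$ as the monodromy ranges over all pseudo-Anosov maps of a given surface. Such a gap is known under a lower bound on the injectivity radius \cite{Bre11}, \cite{HL21}, and along certain sequences of mapping tori \cite{FVP22}. This paper establishes it in general.

The strategy comes from Sanders \cite{San17}. The second fundamental form of a closed minimal surface is the real part of a holomorphic quadratic differential, so it vanishes somewhere. If it is bounded, the surface is nearly geodesic on a disk of definite size around the zero. Sanders showed that, for an almost-Fuchsian group, the hyperbolic Gauss map carries this disk over a disk of definite size in the domain of discontinuity. A fiber has no domain of discontinuity, so our task is to show that these disks survive when the principal curvatures are only bounded by $1+\eps$.

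The difficulty is that the Gauss map need no longer be injective, and a distant part of the surface might return and enter the disk. We watch for this by following Busemann functions along geodesics of the surface. In \S\ref{sec:tech} we show that a geodesic can only turn back after running for a long time beside a closed geodesic along which the surface resembles a parabolic catenoid. In \S\ref{sec:tunnels} we show that a neighborhood of this closed geodesic lifts to a tunnel over a logarithmic spiral. If two turns of the spiral came close together, area could be saved by spanning the gap between them instead. So on a least area surface the turns are well separated, and a geodesic which enters the tunnel cannot use it to come back.

In \S\ref{sec:main} we deduce the following results. All manifolds are orientable, and $\kappa>0$ is a universal constant.

\begin{theorem}\label{thm:fiber}
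Let $M$ be a closed hyperbolic 3-manifold which fibers over the circle with fiber of genus $g$. Every least area surface homotopic to the fiber has a point at which a principal curvature is greater than $1+\kappa/g^4$.
\end{theorem}

This is a special case of a statement about all least area surfaces.

\begin{theorem}\label{thm:general}
Let $f:\Sigma\to M$ be a minimal immersion of a closed surface of genus $g\geq2$ into a complete hyperbolic 3-manifold, with principal curvatures $\pm\lambda$, where $\lambda\geq0$. Assume one of the following:
\begin{itemize}
\item[(a)] $f$ has least area in its homotopy class and $\lambda\leq 1+\kappa/g^4$;
\item[(b)] $M$ has injectivity radius at least $r\in(0,1]$ and $\lambda\leq 1+\kappa r^2/g^2$.
\end{itemize}
Then $f$ is $\pi_1$-injective, and $f_*\pi_1(\Sigma)$ is geometrically finite with non-empty domain of discontinuity.
\end{theorem}

In particular, the surface is quasi-Fuchsian if $M$ has no cusps.

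\subsection{Historical context}

Breslin \cite{Bre11} proved that embedded minimal fibers and Heegaard surfaces have a curvature gap depending on the genus and the injectivity radius. Farre and Vargas Pallete \cite{FVP22} studied least area fibers with injectivity radius tending to zero, and obtained a gap along certain sequences of mapping tori in which a curve is drilled out. A gap depending only on the genus was announced in an early version of the paper of Huang and Lowe \cite{HL21}, and is quoted in that form in \cite{Ver26}. The revised version of \cite{HL21} records that Farre and Vargas Pallete found a mistake in the proof. Its gap theorem assumes a lower bound on the injectivity radius, and the authors ask how far this assumption can be removed.

Theorem \ref{thm:general}(a) removes it for least area surfaces. Part (b) makes the dependence on $g$ and $r$ in the theorems of Breslin and Huang--Lowe explicit, and does not require embeddedness. We make no claim about non-minimizing surfaces in the absence of a bound on the injectivity radius. We do not compute $\kappa$, and we do not know whether the gap in Theorem \ref{thm:fiber} must shrink as $g$ grows.

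For $\lambda\leq1$, Huang and Lowe \cite{HL21} proved geometric finiteness, also building on \cite{San17}. Nguyen, Schlenker and Seppi \cite{NSS25} then showed that such surfaces are quasi-Fuchsian.

Several of our tools are borrowed. Comparison of a surface with horospheres goes back to Epstein \cite{Eps86}. Horocycles on minimal surfaces appear in \cite{FVP22} and \cite{HL21}, and the rigidity behind Proposition \ref{prop:ridge} is used in \cite{NSS25}. Area comparisons with annuli in cusps and Margulis tubes are due to Hass \cite{Has15} and Huang--Wang \cite{HW15}; see also \cite{FVP22}. The new steps are the quantitative construction of the tunnels and the use of such a comparison to separate their turns.

\subsection{Plan of paper}

Notation and standard facts are collected in \S\ref{sec:prelim}. In \S\ref{sec:tech} we study geodesics on which a Busemann function is nearly constant. In \S\ref{sec:tunnels} we construct the tunnels and make our only use of the least area hypothesis. In \S\ref{sec:main} we produce the disks in the domain of discontinuity and prove the two theorems.

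\section{Preliminaries}\label{sec:prelim}

Throughout, $\Sigma$ is a closed, connected, oriented surface of genus $g\geq2$, and $M$ is a complete, oriented hyperbolic 3-manifold. Constants implicit in $O(\cdot)$ are universal.

\subsection{Kleinian groups and hyperbolic geometry}

We use the upper half-space model $\HH=\{(w,z):w\in\C,\ z>0\}$, with boundary $\C\cup\{\infty\}$. For $\mu\in\C$, the flow of the vector field $(1+\mu w)\partial_w$ extends to the isometries
\begin{equation}\label{eq:flow}
\psi_t(w,z)=\Big(e^{\mu t}w+\frac{e^{\mu t}-1}{\mu},\ |e^{\mu t}|\,z\Big).
\end{equation}
This makes sense for complex $t$, and $\psi_t\psi_{t'}=\psi_{t+t'}$. If $\mu\neq0$, then on the boundary $\psi_t(w)+1/\mu=e^{\mu t}(w+1/\mu)$. If $\mu=0$, then $\psi_t$ is the translation $P_t=\exp(tX_0)$, where $X_0=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$.

A Kleinian group is a discrete, torsion-free subgroup $\Gamma<\mathrm{PSL}(2,\C)$. Its domain of discontinuity $\Omega(\Gamma)$ is the complement of its limit set. We need a theorem of Bonahon \cite{Bon86}; see \cite{KL19} for this formulation.

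\begin{theorem}[Bonahon]\label{thm:bonahon}
If a Kleinian group $\Gamma$ is not geometrically finite, then every compact subset of $\HH/\Gamma$ is disjoint from some closed geodesic.
\end{theorem}

\subsection{Minimal surfaces and the parabolic catenoid}

Let $f:\Sigma\to M$ be a minimal immersion. It is \emph{least area} if no piecewise smooth map homotopic to $f$ has smaller area. We also write $f:\tS\to\HH$ for its lift to the universal cover. The lift is equivariant under a homomorphism $\rho$ from $\pi_1(\Sigma)$ onto a Kleinian group $\Gamma$.

Given a unit normal $N$, let $B(X,Y)=\langle\nabla_XY,N\rangle$ be the second fundamental form, with eigenvalues $\pm\lambda$. It is the real part of the holomorphic Hopf differential $\alpha$, which has a zero because $g\geq2$. The induced metric has curvature $-1-\lambda^2$, so
\begin{equation}\label{eq:area}
\operatorname{Area}(\Sigma)\leq4\pi(g-1).
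\end{equation}
Geodesics and distances in $\tS$ always refer to this metric, and geodesics have unit speed. Distances between unit tangent vectors are measured in the Sasaki metric.

Along a geodesic $a$, let $V$ be the unit conormal for which $(\dot a,V,N)$ is positively oriented. Put $k=B(\dot a,\dot a)$. The \emph{Fermi parametrization} is
\[f_a(t,u)=f\big(\exp_{a(t)}(uV)\big),\qquad (t,u)\in\R^2.\]
Since the curvature is at most $-1$, these are global coordinates on $\tS$, and the metric is $du^2+W^2dt^2$ with $W\geq1$. Along any other geodesic $c$ the first Fermi coordinate is monotone, the distance to $a$ is convex, and Hessian comparison gives, in the weak sense,
\begin{equation}\label{eq:sinh}
\varphi''\geq\varphi\qquad\text{for }\varphi=\sinh d(c(\cdot),a).
\end{equation}

Let $F(t)\in\mathrm{PSL}(2,\C)$ take the standard frame at $(0,1)$ to the frame $(\dot a,V,N)$ at $f(a(t))$. The structure equations read
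\begin{equation}\label{eq:frame}
F^{-1}F'=\begin{pmatrix}0&p\\q&0\end{pmatrix},\qquad p=\frac{1+k+i\tau}{2},\quad q=\frac{1-k+i\tau}{2},
\end{equation}
where $\tau=\pm B(\dot a,V)$, so that $k^2+\tau^2=\lambda^2$.

Our model surface is the \emph{parabolic catenoid} of do Carmo and Dajczer \cite{dCD83},
\[\Phi(t,u)=\big(t+iy(u),\,z(u)\big),\qquad z(u)=(\cosh2u)^{-1/2},\quad y(u)=\int_0^uz(v)^3\,dv.\]
It is minimal, with metric $du^2+\cosh(2u)\,dt^2$ and $\lambda=z(u)^2$. Thus $\Phi$ is the Fermi parametrization about the horocycle $u=0$, along which $F(t)=P_t$, and $\lambda=1$ only on this horocycle. The vector $\partial_u\Phi$ makes an angle $\arcsin(z(u)^2)$ with the vertical line. The surface is a tunnel standing on the two lines $\operatorname{Im}w=\pm h$, where $h=y(\infty)<\int_0^\infty z^2=\pi/4$. Since $z(v)\leq\sqrt2e^{-v}$,
\begin{equation}\label{eq:tail}
0<h-y(u)\leq\sqrt2\,e^{-u}z(u)^2\qquad(u\geq0).
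\end{equation}

\subsection{Hyperbolic Gauss map and Busemann functions}

The Gauss maps $\mathcal G^\pm:\tS\to\partial_\infty\HH$ send a point to the endpoint of the geodesic ray in the direction $\pm N$. The Busemann function of $\xi\in\partial_\infty\HH$ is, up to an additive constant,
\[b_\xi(w,z)=\log\frac{|w-\xi|^2+z^2}{z}\quad(\xi\in\C),\qquad b_\infty(w,z)=-\log z.\]
Its gradient is the unit vector pointing away from $\xi$, and has vertical component
\begin{equation}\label{eq:vertical}
\langle\nabla b_\xi,z\partial_z\rangle=\frac{z^2-|w-\xi|^2}{z^2+|w-\xi|^2}.
\end{equation}

Given $\xi$ and a geodesic $c$ in $\tS$, write $b(t)=b_\xi(f(c(t)))$. We call $s=b'$ the \emph{slope}, and we put $n=-\langle\nabla b_\xi,N\rangle$. The Hessian of $b_\xi$ is $\langle\cdot,\cdot\rangle-db_\xi^2$, so
\begin{equation}\label{eq:slope}
s'=1-s^2-kn\ \geq\ 1-|k|-s^2.
\end{equation}

\section{Technical estimates}\label{sec:tech}

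If $\lambda\leq1$, then \eqref{eq:slope} shows that a positive slope stays positive. This section describes what must happen for a positive slope to fall to zero when $\lambda$ is slightly larger.

\medskip
\textbf{Convention:} From now on $\lambda\leq1+\eps$, where $0<\eps\leq1/400$, and $\theta=\sqrt\eps$.
\medskip

The first lemma is standard. It takes the place of the Harnack inequality in \cite{San17}.

\begin{lemma}\label{lem:bounds}
Each covariant derivative of $B$ is bounded by a universal constant. In particular, $v\mapsto B(v,v)$ is $C_0$-Lipschitz on the unit tangent bundle of $\tS$, for a universal $C_0\geq1$.
\end{lemma}

\begin{proof}
Since $\lambda\leq2$, a disk of definite radius about any point is a graph with bounded $C^2$ norm over its tangent plane. Apply the interior Schauder estimates to the minimal surface equation.
\end{proof}

The functions $n$ and $v\mapsto db_\xi(v)$ also have universal Lipschitz constants, because $B$ and the Hessian of $b_\xi$ are bounded.

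\begin{definition}
A geodesic arc in $\tS$ is \emph{slow} for $\xi$ if it has length $1/(2\theta)$ and $0\leq s\leq\theta$ on it. A geodesic arc of length at least $1$, possibly a complete geodesic, is a \emph{$\delta$-ridge} if $|k|\geq1-\delta$ on it.
\end{definition}

Along a $\delta$-ridge with $\delta<1$ we always choose $N$ so that $k>0$.

\begin{lemma}\label{lem:slow}
Suppose $s(t_0)>\theta$, and let $t_1$ be the first zero of $s$ after $t_0$. Then $c|_{[t_0,t_1]}$ contains a slow arc. Every slow arc is an $O(\sqrt\theta)$-ridge.
\end{lemma}

\begin{proof}
Let $t'$ be the last time before $t_1$ at which $s=\theta$. On $[t',t_1]$ we have $0\leq s\leq\theta$, so $s'\geq-2\theta^2$ by \eqref{eq:slope}. Hence $t_1-t'\geq1/(2\theta)$.

On a unit subinterval of a slow arc, \eqref{eq:slope} gives $\int(1+\eps-|k|)\leq3\theta$. The integrand is non-negative and $C_0$-Lipschitz, so it is $O(\sqrt\theta)$ everywhere.
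\end{proof}

Near a ridge, the surface is close to the parabolic catenoid.

\begin{proposition}\label{prop:ridge}
Consider a sequence of surfaces, of any genera, with $\eps\to0$. On each one let $c$ be a complete geodesic, normalized by $F(0)=\mathrm{Id}$, which contains a $\delta$-ridge through $c(0)$. If $\delta\to0$, then $f_c\to\Phi$ smoothly on compact sets.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:bounds}, every subsequence has a further subsequence converging smoothly on compact sets to the Fermi parametrization of a minimal immersion with $\lambda\leq1$. In the limit, $k=1$ on a unit interval containing $0$. There $\tau=0$, and \eqref{eq:frame} gives $F(t)=P_t$. So the limit and $\Phi$ share an arc and have the same tangent planes along it.

Both surfaces are locally analytic graphs solving the same analytic elliptic equation. By uniqueness in the Cauchy--Kovalevskaya theorem, they agree near the interior of the arc. Their Fermi parametrizations are real analytic on $\R^2$, hence equal.
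\end{proof}

\begin{lemma}\label{lem:rigid}
Given $D\geq2$ and $\eta\in(0,1)$, there is $\delta(D,\eta)>0$ such that the following hold whenever $\delta,\eps\leq\delta(D,\eta)$. Let $x$ be a point of a $\delta$-ridge, and let $c$ be the complete geodesic containing that ridge.
\begin{enumerate}
\item Within distance $D$ of $x$ there is no zero of $\alpha$, and $\lambda\leq1/2$ at all points at distance at least $1$ from $c$.
\item If a unit vector $v$ is tangent to a $\delta$-ridge at a point within distance $D$ of $x$, then $v$ or $-v$ is within $\eta$ of some $\dot c(t)$.
\item If $c$ is itself a $\delta$-ridge, then any $\delta$-ridge which comes within $D$ of $c$ stays within $\eta$ of $c$. In particular, distinct complete $\delta$-ridges are at least $D$ apart.
\end{enumerate}
\end{lemma}

\begin{proof}
If (1) or (2) failed, Proposition \ref{prop:ridge} would apply to a sequence of counterexamples. On the catenoid $\lambda=1/\cosh2u$, which gives (1). For (2), a unit subarc of the second ridge through the base point of $v$ subconverges to a geodesic arc on which $\lambda=1$. Such an arc lies in $\{u=0\}$.

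Statement (3) follows from (2) because a ridge is connected, and because complete geodesics at bounded distance from each other coincide.
\end{proof}

A ridge which is long compared to the area of $\Sigma$ must follow a closed geodesic. This is where the genus enters.

\begin{proposition}\label{prop:closing}
Given $\delta>0$, there is $\kappa_1>0$ with the following property. Suppose $g\theta\leq\kappa_1$, and let $c$ be a slow arc for $\xi$. Then there is a complete $\delta$-ridge $a$ such that:
\begin{enumerate}
\item some $\gamma\in\pi_1(\Sigma)$ translates $a$ by a distance $\ell\in[1,1000g]$;
\item $c$ lies within distance $1$ of $a$;
\item the slope of $b_\xi$ along $a$ satisfies $|s|\leq2\theta$ on an interval of length $1/(5\theta)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume $\delta\leq\delta(2,1/2)$. We will choose $\eta$ small in terms of $\delta$, and then $\kappa_1$ small in terms of both. Parametrize $c$ by $[-T,T]$, where $T=1/(4\theta)>1000g$. By Lemma \ref{lem:slow}, $c$ is a $\delta'$-ridge with $\delta'\leq\min\{\delta/2,\delta(50,\eta)\}$.

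We claim that some $x\in c([0,800g])$ has three deck translates $\gamma_1x,\gamma_2x,\gamma_3x$ which lie within $50$ of $c([0,800g])$ and are at least $10$ apart from each other. Let $x_j=c(100j)$ for $0\leq j<8g$.

Suppose first that a non-trivial deck transformation $\beta$ moves some $x_j$ by at most $2$. The $\beta$-orbit of $x_j$ is unbounded, so it contains points whose distances from $x_j$ lie in $[20,22]$ and in $[40,42]$. Together with $x_j$, these prove the claim.

Otherwise, each unit ball centered at an $x_j$ embeds in $\Sigma$. These balls have total area greater than $8\pi g$, so by \eqref{eq:area} some point of $\Sigma$ is covered by three of them. One center then has translates within distance $2$ of three distinct centers, and the claim again holds.

Let $v$ be the tangent vector of $c$ at $x$. Each $\gamma_iv$ is tangent to the ridge $\gamma_ic$. By Lemma \ref{lem:rigid}(2), it is within $\eta$ of $\pm\dot c(t_i)$ for some $t_i\in[-51,800g+51]$. Two of the three signs agree; number them so that these are the first two and $t_1<t_2$. Then $\gamma=\gamma_2\gamma_1^{-1}$ takes $\dot c(t_1)$ to within $2\eta$ of $\dot c(t_2)$, and $9\leq t_2-t_1\leq900g$.

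We now apply the closing lemma, whose constants are uniform because the curvature lies in $[-5,-1]$. The $\gamma$-orbit of the segment from $c(t_1)$ to $\gamma c(t_1)$ is a broken geodesic with sides of length at least $8$ and exterior angles $O(\eta)$. Hence one period of the axis $a$ of $\gamma$ is close to $c|_{[t_1,t_2]}$ in the unit tangent bundle, with an error that tends to zero with $\eta$. This gives (1). For small $\eta$, Lemma \ref{lem:bounds} and periodicity show that $a$ is a $\delta$-ridge.

By Lemma \ref{lem:rigid}(3), all of $c$ lies within $1/2$ of $a$, which gives (2). Then \eqref{eq:sinh} yields $\sinh d(c(t),a)\leq\cosh t/\cosh T$. It follows that for $|t|\leq T/2$ the vector $\dot c(t)$ is within $O(e^{-T/2})$ of a tangent vector of $a$. Since $e^{-T/2}=o(\theta)$ and the slope is a Lipschitz function of the tangent vector, (3) follows.
\end{proof}

This is already enough when the injectivity radius is bounded below.

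\begin{proposition}\label{prop:short}
There is $\kappa_2>0$ such that, if $M$ has injectivity radius at least $r\in(0,1]$ and $g\theta\leq\kappa_2r$, then $\tS$ contains no slow arc.
\end{proposition}

\begin{proof}
Suppose there is a slow arc. Take $a,\gamma,\ell$ from Proposition \ref{prop:closing} with $\delta=1/2$, and center the interval in (3) at $0$. For small $\kappa_2$ we have $\ell\leq1/(10\theta)$.

First, $\rho(\gamma)\neq1$. Indeed, choose a Busemann function with slope $1$ at $a(0)$. By Lemma \ref{lem:slow} it increases along $a$ for time at least $1/(2\theta)$, so $f(a(\ell))\neq f(a(0))$.

Now normalize so that $f(a(0))=(0,1)$ and $\xi=\infty$. For $A\in\mathrm{SL}(2,\C)$ we have $b_\infty(A(0,1))=2\log|e_2A|$, where $e_2A$ is the second row of $A$. Let $m=\lfloor1/(10\theta\ell)\rfloor$, and let $A$ represent $\rho(\gamma)^m$. By (3), $|e_2A^{\pm1}|\leq e^{1/10}$. Since $A+A^{-1}=(\operatorname{tr}A)\,\mathrm{Id}$, we get $|\operatorname{tr}A|\leq2e^{1/10}$, so $A$ has translation length less than $2$. Hence $\rho(\gamma)$ has translation length at most $2/m\leq40\theta\ell=O(g\theta)$. For small $\kappa_2$ this is less than $2r$, a contradiction.
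\end{proof}

\section{Tunnels in a least area surface}\label{sec:tunnels}

Proposition \ref{prop:ridge} describes a neighborhood of a ridge one compact piece at a time. We now show that, along the closed ridge of Proposition \ref{prop:closing}, the pieces line up along a single orbit of a flow \eqref{eq:flow}. Fix a Riemannian metric on $\mathrm{PSL}(2,\C)$.

\begin{definition}
An \emph{$\eta$-tunnel} is a complete $\eta$-ridge $a$ which covers a closed geodesic of $\Sigma$ and has the following property. In suitable upper half-space coordinates there is $\mu\in\C$, with $|\mu|\leq\eta$ and either $\mu=0$ or $\operatorname{Re}\mu\neq0$, such that $\psi_{-t}F(t)$ is within $\eta$ of the identity for every $t\in\R$.
\end{definition}

By Proposition \ref{prop:ridge}, as $\eta,\eps\to0$ we have
\begin{equation}\label{eq:tunnel}
\psi_{-t}\,f_a(t+\cdot\,,\cdot)\longrightarrow\Phi
\end{equation}
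smoothly on compact sets, uniformly over all $\eta$-tunnels and all $t\in\R$.

\begin{proposition}\label{prop:tunnel}
Given $\eta>0$, there is $\kappa_3>0$ such that, if $g^2\theta\leq\kappa_3$, then every slow arc lies within distance $1$ of an $\eta$-tunnel.
\end{proposition}

\begin{proof}
Consider a sequence of surfaces and slow arcs with $g^2\theta\to0$. Proposition \ref{prop:closing} provides $\delta$-ridges $a$ with $\delta\to0$ and periods $\ell$ with $\ell^2\theta\to0$. It suffices to show that $a$ is eventually an $\eta$-tunnel.

Let $I$ be the interval in Proposition \ref{prop:closing}(3). Integrating the equality in \eqref{eq:slope} gives $\int_I(1-kn)\leq5\theta$, and so
\begin{equation}\label{eq:mean}
\int_I(1+\eps-k)+\int_Ik(1-n)\leq6\theta.
\end{equation}
Both integrands are non-negative, and $k\geq1/2$. As $n$ is Lipschitz, $n\to1$ uniformly on $I$.

Put $\omega(t)=1/\big(F(t)^{-1}\xi\big)$. By \eqref{eq:vertical}, $n=(1-|\omega|^2)/(1+|\omega|^2)$. Hence $\omega\to0$ uniformly on $I$, and eventually $|\omega|^2\leq1-n$. The entry $p$ in \eqref{eq:frame} satisfies
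\[4|p-1|^2=\lambda^2-2k+1\leq2(1+\eps-k)+\eps^2.\]
By \eqref{eq:mean} and the Cauchy--Schwarz inequality, the function $E=|\omega|+|p-1|$ has mean value $O(\theta)$ on $I$. Averaging over starting points in the first half of $I$, and shifting the parameter, we may assume that $[0,\ell]\subset I$ and
\begin{equation}\label{eq:window}
E(0)+E(\ell)+\frac1\ell\int_0^\ell E=O(\theta).
\end{equation}

Let $Q(\omega)=\left(\begin{smallmatrix}1&0\\\omega&1\end{smallmatrix}\right)$ and $G=F\,Q(\omega)$. Every $G(t)$ takes $\infty$ to $\xi$, so $G^{-1}G'$ is upper triangular. Computing its first row from \eqref{eq:frame}, we find
\[G^{-1}G'=\begin{pmatrix}p\omega&p\\0&-p\omega\end{pmatrix}.\]
Choose coordinates on $\HH$ so that $G(0)=\mathrm{Id}$. Then $G_{11}'=p\omega G_{11}$ and $(G_{11}G_{12})'=pG_{11}^2$. By \eqref{eq:window}, for $0\leq t\leq\ell$ the matrix $G(t)$ has the form
\begin{equation}\label{eq:form}
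\begin{pmatrix}1+O(\ell\theta)&t+O(\ell^2\theta)\\O(\theta)&1+O(\ell\theta)\end{pmatrix}.
\end{equation}
The holonomy $\rho(\gamma)=F(\ell)F(0)^{-1}=G(\ell)\,Q(\omega(0)-\omega(\ell))$ has the same form, with $t=\ell$.

Conjugation by $\operatorname{diag}(\ell^{-1/2},\ell^{1/2})$ turns $\rho(\gamma)$ into $P_1+O(\ell\theta)$. The exponential map is a local diffeomorphism at the nilpotent element $X_0$, so this matrix equals $\exp(X_0+O(\ell\theta))$. Conjugating back, we obtain $\rho(\gamma)=\exp(\ell X)$, where $X\to X_0$ and $\exp(tX)$ has the form \eqref{eq:form} for $0\leq t\leq\ell$.

Multiplying a matrix of the form \eqref{eq:form} on the left by $P_{-t}$ gives $\mathrm{Id}+O(\ell^2\theta)$. Therefore
\[\exp(-tX)F(t)=\big(P_{-t}\exp(tX)\big)^{-1}\big(P_{-t}G(t)\big)\,Q(-\omega(t))\longrightarrow\mathrm{Id}\]
uniformly on $[0,\ell]$. The left side is $\ell$-periodic, so the convergence is uniform on $\R$.

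The vector field of $X$ converges to $\partial_w$, so it has a zero converging to $\infty$. After a change of coordinates tending to the identity, it equals $(1+\mu w)\partial_w$ with $\mu\to0$. Finally, $\rho(\gamma)=\psi_\ell$ is conjugate to an element near $P_1$, so it is non-trivial. It is not elliptic, since $\Gamma$ is Kleinian. Hence $\mu=0$ or $\operatorname{Re}\mu\neq0$.
\end{proof}

A tunnel stands over the two curves $t\mapsto\psi_t(\pm ih)$. When $\mu$ is nearly imaginary these are tightly wound spirals. The next proposition limits how tightly they can be wound.

\begin{proposition}\label{prop:separation}
There are universal constants $r_0,\eta_0\in(0,1)$ such that, if $f$ is least area and $\eta,\eps\leq\eta_0$, then every $\eta$-tunnel satisfies
\[|\psi_t(w')-w|\geq r_0\max\{1,|e^{\mu t}|\}\]
for all $w,w'\in\{ih,-ih\}$ and all real $t$ with $|t|\geq1$.
\end{proposition}

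\begin{proof}
Since $|\psi_t(w')-w|=|e^{\mu t}|\,|\psi_{-t}(w)-w'|$, it is enough to prove the lower bound $r_0$. If this fails, there is a sequence of tunnels with $\eta,\eps\to0$, and real times $|t_j|\geq1$, such that $\psi_{t_j}(w')\to w$ for fixed $w,w'$. Here $\mu=\mu_j\to0$. As $w-w'$ is imaginary, we must have $|t_j|\to\infty$ and, eventually, $\mu\neq0$. Moreover,
\[e^{\mu t_j}=\frac{1+\mu\,\psi_{t_j}(w')}{1+\mu w'}=1+\mu\big(w-w'+o(1)\big).\]
So $\psi_{t_j}=\psi_{\zeta_j}$ for complex numbers $\zeta_j\to w-w'$. For large $j$ the number $\zeta_j$ is not real, because $\operatorname{Re}\mu\neq0$ and $t_j\neq\zeta_j$.

The real numbers $y$ such that $\psi_{iy}=\psi_t$ for some real $t$ form a subgroup of $\R$. It contains the non-zero number $\operatorname{Im}\zeta_j$, which tends to $0$ or to $\pm2h$. In either case these subgroups contain elements tending to $2h$. We obtain real numbers $T_j$ with
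\begin{equation}\label{eq:return}
\psi_{T_j}\longrightarrow P_{2ih}.
\end{equation}
In other words, one wall of the tunnel nearly meets the opposite wall of another turn.

We use this to decrease the area. Let $U=\{|u|\leq1\}\subset\tS$, in Fermi coordinates about $a$. By Lemma \ref{lem:rigid}(3), distinct deck translates of $U$ are disjoint. The stabilizer of $U$ is infinite cyclic and acts by translations in $t$. Foliate $U$ by the straight coordinate segments from $(t+T_j,-1)$ to $(t,1)$. Define $\hat f$ to send each segment, at constant speed, to the geodesic of $\HH$ from $f_a(t+T_j,-1)$ to $f_a(t,1)$.

This map agrees with $f$ on $\partial U$ and is equivariant under the stabilizer. Extend it equivariantly to the translates of $U$, and by $f$ elsewhere. The result is a piecewise smooth $\rho$-equivariant map. By the geodesic homotopy, it descends to a map $\Sigma\to M$ homotopic to $f$.

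The area of $f|_U$ per unit of $t$ is at least $2$, since $W\geq1$. To compute the same quantity for $\hat f$ at a given $t$, apply $\psi_{-t}$. By \eqref{eq:tunnel} and \eqref{eq:return}, the two boundary curves converge smoothly, uniformly in $t$, to the horizontal lines
\[t'\mapsto\big(t'+i(2h-y(1)),\,z(1)\big)\qquad\text{and}\qquad t'\mapsto\big(t'+iy(1),\,z(1)\big).\]
The geodesics joining corresponding points of these lines have length at most $2(h-y(1))/z(1)$. They lie at height at least $z(1)$, so they move with speed at most $1/z(1)$. By \eqref{eq:tail}, the area of $\hat f|_U$ per unit of $t$ converges uniformly to a number which is at most
\[\frac{2(h-y(1))}{z(1)^2}\leq\frac{2\sqrt2}{e}<2.\]
So $\hat f$ eventually has smaller area than $f$ on $\Sigma$, a contradiction.
\end{proof}

\section{Main results}\label{sec:main}

We now assume hypothesis (a) or (b) of Theorem \ref{thm:general}, and take $\eps=\kappa/g^4$ or $\eps=\kappa r^2/g^2$ accordingly.

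We fix universal constants in the following order. Let $\delta_0=\min\{1/2,\delta(2,1/2)\}$. Choose $L\geq2$ so large that
\[z_L:=z(L)\leq r_0/100\qquad\text{and}\qquad\cosh1/\cosh L\leq1/100.\]
Next, using \eqref{eq:tail}, \eqref{eq:tunnel} and Lemma \ref{lem:rigid}, choose $\eta\leq\min\{\eta_0,\delta_0,1/5\}$ so small that, when $\eps\leq\eta$, every $\eta$-tunnel $a$ has the following properties. Here $t$ is arbitrary and $(w,z)=\psi_{-t}f_a(t,u)$.
\begin{itemize}
\item[(T1)] If $|u|\leq L$, then $|w|\leq1$ and $z\geq z_L/2$.
\item[(T2)] If $u=\pm L$, then $|w\mp ih|\leq z_L$ and $z\leq2z_L$, and $\pm\partial_uf_a$ makes an angle at most $1/50$ with the downward vertical.
\item[(T3)] All zeros of $\alpha$ and all other $\eta$-tunnels are at distance at least $4L$ from $a$. At distances between $1$ and $4L$ from $a$, we have $\lambda\leq1/2$.
\end{itemize}
Put $\sigma=\delta_0^2/(16C_0)$. Finally, take $\kappa$ so small that $\eps\leq\eta$, $\theta<\sigma$, and Propositions \ref{prop:short} and \ref{prop:tunnel} apply in cases (b) and (a) respectively.

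Let $\mathcal T\subset\tS$ be the union of all $\eta$-tunnels in case (a), and the empty set in case (b). In both cases, every slow arc lies within distance $1$ of a tunnel in $\mathcal T$.

The next proposition says that a geodesic moving away from $\xi$ cannot use the tunnels to return.

\begin{proposition}\label{prop:ray}
Let $c$ be a geodesic with $s(t_0)>\theta$ and $d(c(t_0),\mathcal T)\geq L$. Then $b(t)\geq b(t_0)-4$ for all $t\geq t_0$. If also $d(c(t),\mathcal T)\geq L$, then $b(t)\geq b(t_0)$.
\end{proposition}

\begin{proof}
This is clear if $s$ stays positive. Otherwise, by Lemma \ref{lem:slow}, there is a slow arc between $t_0$ and the first zero of $s$. We are then in case (a), and the arc lies within distance $1$ of a tunnel $a$. By convexity, the times at which $d(c(t),a)<L$ form an interval $(t_-,t_+)$ containing the slow arc, with $t_0\leq t_-<t_+\leq\infty$. On $[t_0,t_-]$ the slope is positive, so $b$ increases.

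Let $\varphi=\sinh d(c(\cdot),a)$. By \eqref{eq:sinh}, $\varphi'^2-\varphi^2$ does not decrease as we move along $c$ in a direction of increasing $\varphi$. So $\varphi'^2\geq\sinh^2L-\sinh^21$ at $t_-$, and at $t_+$ if it is finite. At these times the sine of the angle between $\dot c$ and the line spanned by $\partial_u$ is thus at most $\cosh1/\cosh L$. By (T2), in the coordinates of the tunnel, $f\circ c$ points within an angle $1/25$ of straight up at $t_-$, and within $1/25$ of straight down at $t_+$.

Shift the parameter of $a$, and change coordinates by the corresponding $\psi_t$, so that $c(t_-)$ has Fermi coordinates $(0,\pm L)$. Let $w_0=\pm ih$, with the same sign.

\emph{Entering the tunnel.} Write $f(c(t_-))=(w,z)$. Since $s(t_-)>0$, the vertical component of $\nabla b_\xi$ there is at least $-1/25$. By \eqref{eq:vertical}, $\xi\neq\infty$ and $|w-\xi|\leq2z$. With (T2), this gives
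\begin{equation}\label{eq:entry}
|\xi-w_0|\leq5z_L,\qquad|\xi|\leq1,\qquad b(t_-)\leq\log(10z_L).
\end{equation}

\emph{Inside the tunnel.} Let $(w,z)=f_a(t,u)$ with $|u|\leq L$. If $|e^{\mu t}|\geq1/2$, then (T1) gives $b_\xi(w,z)\geq\log z\geq\log(z_L/4)$. If $|e^{\mu t}|<1/2$, then (T1) gives $|w+1/\mu|\leq(1+1/|\mu|)/2$, whereas $|\xi+1/\mu|\geq1/|\mu|-1$. As $|\mu|\leq1/5$, we get $|w-\xi|\geq1$, and so $b_\xi(w,z)\geq\log(2|w-\xi|)>0$. Comparing with \eqref{eq:entry}, we find that
\[b\geq b(t_-)-\log40>b(t_0)-4\qquad\text{on }(t_-,t_+).\]
If $t_+=\infty$, the proof is finished.

\emph{Leaving the tunnel.} Let $c(t_+)$ have Fermi coordinates $(t_*,\pm L)$, and let $w_1=\pm ih$, with this sign. The first Fermi coordinate is monotone along $c$. It changes by at least $1$ along the slow arc, which has length at least $10$. Hence $|t_*|\geq1$.

Write $f(c(t_+))=(w,z)$ and $R=\max\{1,|e^{\mu t_*}|\}$. By (T2), $z\leq2Rz_L$ and $|w-\psi_{t_*}(w_1)|\leq Rz_L$. Proposition \ref{prop:separation} and \eqref{eq:entry} give
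\[|w-\xi|\geq r_0R-Rz_L-5z_L\geq94Rz_L\geq47z.\]
By \eqref{eq:vertical}, the downward component of $\nabla b_\xi$ exceeds $0.99$, so $s(t_+)>1/2>\theta$. Also
\[b(t_+)\geq\log\big(|w-\xi|^2/z\big)>\log(10z_L)\geq b(t_-)\geq b(t_0).\]
By (T3), $d(c(t_+),\mathcal T)=L$. So $t_+$ satisfies the hypotheses imposed on $t_0$, and we can repeat the argument. Each repetition advances time by at least $1/(2\theta)$, so every $t\geq t_0$ is reached.
\end{proof}

Where $|k|$ is definitely less than $1$, even a slightly negative slope becomes positive. This gives the room needed to find an open set of points $\xi$.

\begin{proposition}\label{prop:barrier}
Let $c$ be a geodesic with $d(c(0),\mathcal T)\geq2L$ and $|k(0)|\leq1-\delta_0$.
\begin{enumerate}
\item If $s(0)\geq-\sigma$, then $b(t)\geq b(0)-5$ for all $t\geq0$.
\item If $s(0)\geq0$, then $b(t)>b(0)$ for all $t>0$ with $d(c(t),\mathcal T)\geq L$.
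\end{enumerate}
\end{proposition}

\begin{proof}
Let $t_0=\delta_0/(2C_0)<1$. By Lemma \ref{lem:bounds}, $|k|\leq1-\delta_0/2$ on $[0,t_0]$. On this interval, \eqref{eq:slope} gives $s'\geq\delta_0/4=2\sigma/t_0$ whenever $|s|\leq\sigma$. Hence $s(t_0)\geq\sigma>\theta$, and in case (2) the slope is positive on $(0,t_0]$. Since $|s|\leq1$ and $d(c(t_0),\mathcal T)\geq L$, both statements follow from Proposition \ref{prop:ray}.
\end{proof}

We can now extend the theorem of Sanders beyond the bound $\lambda<1$.

\begin{theorem}\label{thm:disks}
Let $x\in\tS$ be a zero of $\alpha$. The open disks of angular radius $\sigma$ about $\mathcal G^+(x)$ and $\mathcal G^-(x)$, as seen from $f(x)$, are contained in $\Omega(\Gamma)$.
\end{theorem}

\begin{proof}
Let $\Delta$ be one of these disks, and let $\xi\in\Delta$. Every geodesic issuing from $x$ has $k(0)=0$ and $|s(0)|\leq\sigma$. By (T3), $d(x,\mathcal T)\geq4L$. These geodesics cover $\tS$, so Proposition \ref{prop:barrier}(1) gives
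\begin{equation}\label{eq:horoball}
b_\xi\geq b_\xi(f(x))-5\qquad\text{on }f(\tS).
\end{equation}
If $\Delta$ contained a limit point, there would be an orbit point of $f(x)$, at distance greater than $5$ from $f(x)$, on the ray from $f(x)$ to some $\xi\in\Delta$. This contradicts \eqref{eq:horoball}.
\end{proof}

\subsection{Geometric finiteness and least area fibers}

It remains to prove the two theorems stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:general}]
Let $x$ be a zero of $\alpha$. Theorem \ref{thm:disks} shows that $\Omega(\Gamma)\neq\emptyset$.

Let $\gamma\in\pi_1(\Sigma)$ be non-trivial. Then $\gamma x$ is another zero of $\alpha$, so $d(\gamma x,\mathcal T)\geq4L$. Apply Proposition \ref{prop:barrier}(2), with $\xi=\mathcal G^+(x)$, to the geodesic from $x$ to $\gamma x$. It gives $b_\xi(\rho(\gamma)f(x))>b_\xi(f(x))$. Hence $\rho(\gamma)\neq1$, and $f$ is $\pi_1$-injective.

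Now suppose that $\rho(\gamma)$ is loxodromic, with attracting and repelling fixed points $\xi_+$ and $\xi_-$. Let $c\subset\tS$ be the axis of $\gamma$, oriented in the direction of translation. By Lemma \ref{lem:rigid}(3), the axes which are $\delta_0$-ridges project to disjoint simple closed geodesics of $\Sigma$. They account for at most $3g-3$ closed geodesics of $\HH/\Gamma$. Assume that $c$ is not one of them; in particular, it is not a tunnel.

We may parametrize $c$ so that $d(c(0),\mathcal T)\geq2L$ and $|k(0)|\leq1-\delta_0$. This is clear if $c$ stays at distance at least $2L$ from $\mathcal T$. Otherwise $c$ comes closer than $2L$ to a tunnel $a$. Its distance to $a$ is unbounded, so it has a point at distance exactly $2L$ from $a$, and this point works by (T3).

The function $b_{\xi_+}$ is unbounded below along $f\circ c$ in forward time, and $b_{\xi_-}$ is unbounded below in backward time. Proposition \ref{prop:barrier}(1), applied in both directions, forces
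\[\langle\nabla b_{\xi_+},\dot c(0)\rangle<-\sigma\qquad\text{and}\qquad\langle\nabla b_{\xi_-},\dot c(0)\rangle>\sigma.\]
So $\xi_+$ and $\xi_-$ subtend an angle at least $2\sigma$ at $f(c(0))$. The axis of $\rho(\gamma)$ therefore passes within $\operatorname{arccosh}(1/\sin\sigma)$ of $f(\tS)$.

Thus all but finitely many closed geodesics of $\HH/\Gamma$ meet a fixed compact neighborhood of the image of $\Sigma$. After enlarging this compact set, they all do. By Theorem \ref{thm:bonahon}, $\Gamma$ is geometrically finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fiber}]
The fiber group is a non-trivial normal subgroup of the cocompact group $\pi_1(M)$, so its limit set is all of $\partial_\infty\HH$. If a least area fiber satisfied $\lambda\leq1+\kappa/g^4$ everywhere, Theorem \ref{thm:disks} would give a disk disjoint from this limit set.
\end{proof}

\end{document}
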